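\documentclass[a4paper,oneside,reqno]{amsart}

\usepackage{amssymb}
\usepackage{geometry}
\usepackage{hyperref}

\allowdisplaybreaks

\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Sph}{\mathbb{S}^{N-1}}
\newcommand{\Ds}{(-\Delta)^s}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cG}{{\mathcal G}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\eps}{\varepsilon}

\theoremstyle{definition}
\newtheorem{defi}{Definition}[section]
\newtheorem{remark}[defi]{Remark}

\theoremstyle{plain}
\newtheorem{thm}[defi]{Theorem}
\newtheorem{prop}[defi]{Proposition}
\newtheorem{lemma}[defi]{Lemma}
\newtheorem{cor}[defi]{Corollary}

\numberwithin{equation}{section}

\title{The Saint-Venant inequality for all positive powers of the Laplacian}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
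We prove that balls maximize the torsional rigidity of $\Ds$ under Dirichlet conditions among all open sets of given measure, for every $s>0$ and in every dimension. The inequality holds with an explicit remainder, quadratic in the Fraenkel asymmetry, and it extends to nonuniform loads. The main tool is a Hardy inequality, valid in arbitrary open sets and sharp in balls, which we derive from Boggio's formula for an interval and a point inversion. As an application, we obtain the Faber--Krahn inequality for $s\in(0,1)$ with the optimal quadratic remainder.
\end{abstract}
\maketitle

\section{Introduction}

This paper is about isoperimetric inequalities for the Dirichlet problem
\begin{equation}\label{problem}
\Ds u=f\quad\text{in }\Omega,\qquad u\in\cH^s_0(\Omega),
\end{equation}
where $s>0$ is any real number, $N\geq1$, and $\Omega\subset\R^N$ is an open set with $0<|\Omega|<\infty$. Here $\cH^s_0(\Omega)$ is the closure of $C^\infty_c(\Omega)$ in $H^s(\R^N)$. For $s\in\N$ this is the polyharmonic Dirichlet problem, and $s=2$ describes a clamped plate. For $s\notin\N$ the problem is nonlocal. We write $\cG_\Omega f$ for the weak solution of \eqref{problem} and $\cE_s(u):=\|(-\Delta)^{s/2}u\|^2_{L^2(\R^N)}$ for the energy.

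In balls and half-spaces the Dirichlet problem is solved by explicit kernels \cite{DG17,AJS18a,ADFJS19}. Abatangelo, Dipierro, Fall, Jarohs, and Salda\~na observe at the end of \cite{ADFJS19} that their results do not carry over readily to other domains. For $s>1$ the usual substitutes for explicit formulas are missing too, since the maximum principle and the P\'olya--Szeg\H{o} inequality both fail in general \cite{GGS10,AJS18b,AJ24}. We show that the explicit formulas for an \emph{interval} nevertheless lead to sharp estimates in every open set.

The \emph{torsion function} and the \emph{torsional rigidity} of $\Omega$ are
\[
\tau_\Omega:=\cG_\Omega1\qquad\text{and}\qquad T_s(\Omega):=\int_\Omega\tau_\Omega\ dx=\sup_{u\in\cH^s_0(\Omega)\setminus\{0\}}\frac{\big(\int_\Omega u\ dx\big)^2}{\cE_s(u)}.
\]
For a ball one has (see \cite{DKK17,AJS18a})
\begin{equation}\label{ball}
\tau_{B_R}(x)=\frac{(R^2-|x|^2)_+^s}{\Lambda_{N,s}},\qquad \Lambda_{N,s}:=\frac{4^s\,\Gamma(s+1)\,\Gamma(\frac N2+s)}{\Gamma(\frac N2)}.
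\end{equation}
Let $\Omega^*$ be the ball centered at the origin with $|\Omega^*|=|\Omega|$. We define the Fraenkel asymmetry $\cA(\Omega)$ and a constant $c_N$ by
\[
\cA(\Omega):=\inf_{z\in\R^N}\frac{|\Omega\,\triangle\,(z+\Omega^*)|}{|\Omega|},\qquad c_N:=\frac{1}{8N\,12^{N+2}}.
\]
Our main result is the following.

\begin{thm}\label{thm:SV}
Let $N\geq1$, $s>0$, and let $\Omega\subset\R^N$ be open with $0<|\Omega|<\infty$. Then
\begin{equation}\label{SV}
T_s(\Omega)\leq e^{-c_Ns\,\cA(\Omega)^2}\,T_s(\Omega^*).
\end{equation}
In particular, balls maximize $T_s$ among open sets of given measure, and every maximizer is a ball up to a null set.
\end{thm}

For $s=1$ the inequality $T_s(\Omega)\leq T_s(\Omega^*)$ is Saint-Venant's conjecture, proved by P\'olya \cite{P48}. For $s\in(0,1)$ it follows from the fractional P\'olya--Szeg\H{o} inequality \cite{AL89}. The case $s=2$ was settled only recently, by Ashbaugh, Bucur, Laugesen, and Leylekian \cite{ABLL25}. To our knowledge, it was open for every other $s>1$ and $N\geq2$, including all integers $s\geq3$.

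For $N\geq2$ the exponent $2$ in \eqref{SV} is optimal, and so is the linear dependence on $s$, see Remark~\ref{rem:final}. A quadratic remainder was obtained for $s=1$ by Brasco, De Philippis, and Velichkov \cite{BDV15}. Their proof uses free boundary regularity and does not give the value of the constant.

Theorem \ref{thm:SV} is the case $f=1$ of a comparison result for arbitrary loads, which may change sign. Below, $f^*$ is the symmetric decreasing rearrangement of $|f|$.

\begin{thm}\label{thm:load}
Let $N$, $s$, and $\Omega$ be as in Theorem \ref{thm:SV}, and let $f\in L^2(\Omega)$. Then
\begin{equation}\label{load}
\int_\Omega f\,\cG_\Omega f\ dx\leq e^{-c_Ns\,\cA(\Omega)^2}\int_{\Omega^*}(f^*)^2\,\tau_{\Omega^*}\ dx.
\end{equation}
\end{thm}

\begin{cor}\label{cor:L1}
Let $N$, $s$, and $\Omega$ be as in Theorem \ref{thm:SV}. If $u\in\cH^s_0(\Omega)$ and $f$ is measurable with $|f|\leq1$, then
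\begin{equation}\label{L1}
\|u\|_{L^1(\Omega)}^2\leq e^{-c_Ns\,\cA(\Omega)^2}\,T_s(\Omega^*)\,\cE_s(u)\qquad\text{and}\qquad \|\cG_\Omega f\|_{L^1(\Omega)}\leq e^{-c_Ns\,\cA(\Omega)^2}\,T_s(\Omega^*).
\end{equation}
\end{cor}

Both inequalities become equalities if $\Omega$ is a ball, $u=\tau_\Omega$, and $f=1$. The absolute values in \eqref{L1} matter, because for $s>1$ even $\tau_\Omega$ can change sign \cite{GS14}. For $s=2$, nonuniform loads are treated in \cite{ABLL25} when $N=2$.

Our next result concerns the first eigenvalue
\[
\lambda_s(\Omega):=\inf\big\{\cE_s(u)\;:\;u\in\cH^s_0(\Omega),\ \|u\|_{L^2(\Omega)}=1\big\}.
\]

\begin{thm}\label{thm:FK}
Let $N\geq1$ and $s\in(0,1)$. There is $C(N,s)=C>0$ such that, for every open set $\Omega\subset\R^N$ with $0<|\Omega|<\infty$,
\begin{equation}\label{FK}
\lambda_s(\Omega)\geq\big(1+C\cA(\Omega)^2\big)\,\lambda_s(\Omega^*).
\end{equation}
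\end{thm}

This is the fractional counterpart of the main theorem of \cite{BDV15}, and the exponent is again optimal for $N\geq 2$. The best earlier result known to us is due to Brasco, Cinti, and Vita \cite{BCV20}, who obtained the exponent $3/s$. We do \emph{not} prove the Faber--Krahn inequality for $s>1$. That problem contains Rayleigh's conjecture for the clamped plate, which was proved for $N=2,3$ in \cite{N95,AB95}. For $N=1$ see \cite{AJ24}, and for what our method gives see Remark \ref{rem:final}.

\medskip

All these results rest on a Hardy inequality. For $x\in\Omega$ and any $\eps>0$ with $B_\eps(x)\subset\Omega$, let
\begin{equation}\label{weight}
\varrho_\Omega(x):=\eps^2\exp\Big(\frac{2}{\omega_N}\int_{\Omega\setminus B_\eps(x)}\frac{dy}{|x-y|^N}\Big),
\end{equation}
where $\omega_N$ is the measure of the unit sphere. This does not depend on $\eps$, and $\varrho_{B_R}(x)=R^2-|x|^2$.

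\begin{thm}\label{thm:Hardy}
Let $N$, $s$, and $\Omega$ be as in Theorem \ref{thm:SV}. Then
\begin{equation}\label{Hardy}
\cE_s(u)\geq\Lambda_{N,s}\int_\Omega\frac{u^2}{\varrho_\Omega^s}\ dx\qquad\text{for all }u\in\cH^s_0(\Omega).
\end{equation}
Equality holds if $\Omega$ is a ball and $u=\tau_\Omega$.
\end{thm}

The right-hand side of \eqref{Hardy} involves only $|u|$ and a convolution of the characteristic function of $\Omega$ with a decreasing kernel. Riesz's rearrangement inequality therefore applies to it, although it does not apply to $\cE_s$.

We prove \eqref{Hardy} by restricting $u$ to lines. Nothing is lost in a ball, because on every chord $(R^2-|x|^2)^s$ is the same multiple of the torsion function of that chord. The difficulty lies in nonconvex sets and $s\notin\N$. A line then meets $\Omega$ in several intervals, and these interact through a singular kernel whose sign depends on $s$. We control this interaction by explicit solutions built with the point inversion of \cite{ADFJS19}.

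Several ingredients come from earlier work. Averaging one-dimensional Hardy inequalities over lines is a method of Davies \cite{D84}, used by Owen \cite{O99} for $s\in\N$ and by Loss and Sloane \cite{LS10} for fractional energies of order $s<1$. The function $-\log\varrho_\Omega$ was introduced by Chen and Weth \cite{CW19} for the logarithmic Laplacian, and it is used in \cite{JSW20} to bound $\cG_\Omega$ for $s\in(0,1)$. Riesz's inequality is applied to integrals over chords in \cite{HL22}. Quadratic remainders in Riesz's inequality are due to Christ \cite{C17} and to Frank and Lieb \cite{FL21}; the case we need has a short direct proof. Finally, the idea of deducing eigenvalue stability from torsion stability is taken from \cite{BDV15}.

\medskip

Section \ref{pre:sec} recalls the explicit formulas and the rearrangement inequalities that we use. Theorem \ref{thm:Hardy} is proved in Section \ref{hardy:sec}. Section \ref{comp:sec} contains the proofs of Theorems \ref{thm:SV} and \ref{thm:load} and of Corollary \ref{cor:L1}. Section \ref{eig:sec} contains the proof of Theorem \ref{thm:FK} and some final remarks.

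\subsection{Notation}

We write $B_r(x)$ for the open ball of center $x$ and radius $r$, $B_r:=B_r(0)$, and $B:=B_1$. The symbol $de$ denotes the rotation invariant \emph{probability} measure on $\Sph$, and $\omega_N=N|B|$. For $N=1$ this means $\mathbb S^0=\{\pm1\}$ and $\omega_1=2$, and radial means even. Functions on $\Omega$ are real-valued and extended by zero, and $\|\cdot\|_p$ is the norm of $L^p(\R^N)$. The unitary Fourier transform is $\cF$, and
\[
\cE_s(u,v):=\int_{\R^N}|\xi|^{2s}\,\cF u\,\overline{\cF v}\ d\xi,\qquad \cE_s(u)=\cE_s(u,u).
\]
For a bounded interval $I=(a,b)$ we let $\rho_I(x):=(x-a)(b-x)$ for all $x\in\R$.

\section{Preliminary results and definitions}\label{pre:sec}

\subsection{Weak solutions}

If $u\in\cH^s_0(\Omega)$, then $|\cF u|^2\leq(2\pi)^{-N}|\Omega|\,\|u\|_2^2$. Splitting $\|\cF u\|_2^2$ into low and high frequencies gives $\|u\|_2^2\leq C(N,s,|\Omega|)\,\cE_s(u)$. Hence, for each $f\in L^2(\Omega)$, there is a unique $\cG_\Omega f\in\cH^s_0(\Omega)$ with
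\[
\cE_s(\cG_\Omega f,v)=\int_\Omega fv\ dx\qquad\text{for all }v\in\cH^s_0(\Omega).
\]

\begin{lemma}\label{lem:cross}
Let $s>0$ and let $v,w\in C^\infty_c(\R)$ have disjoint supports. Then
\[
\cE_s(v,w)=-\Gamma(2s+1)\,\frac{\sin(\pi s)}{\pi}\int_\R\int_\R\frac{v(x)w(y)}{|x-y|^{1+2s}}\ dx\,dy.
\]
\end{lemma}

\begin{proof}
For $s\in\N$ both sides vanish. For $s\in(0,1)$ this is the singular integral representation of $\Ds$ in dimension one. For $s=m+\sigma$ with $m\in\N$ and $\sigma\in(0,1)$, apply that case to $\cE_s(v,w)=\cE_\sigma(v^{(m)},w^{(m)})$ and integrate by parts, using
\[
\partial_x^m\partial_y^m|x-y|^{-1-2\sigma}=(-1)^m\frac{\Gamma(2s+1)}{\Gamma(2\sigma+1)}|x-y|^{-1-2s},\qquad (-1)^m\sin(\pi\sigma)=\sin(\pi s).\qedhere
\]
\end{proof}

\subsection{The Green function of an interval}

Let $I\subset\R$ be a bounded open interval. By Boggio's formula for arbitrary $s>0$ (see \cite[Theorem 1]{DG17} and \cite[Theorem 1.1]{AJS18a}), for $f\in C^\infty(\overline I)$ we have $\cG_If(x)=\int_IG_I(x,t)f(t)\,dt$, where
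\[
G_I(x,t)=\frac{|x-t|^{2s-1}}{4^s\,\Gamma(s)^2}\int_0^{\frac{4\rho_I(x)\rho_I(t)}{|I|^2|x-t|^2}}\frac{r^{s-1}}{\sqrt{r+1}}\ dr.
\]
We only use that $G_I$ is symmetric and positive. Since $\Lambda_{1,s}=\Gamma(2s+1)$, formula \eqref{ball} reads
\begin{equation}\label{tauI}
\Gamma(2s+1)\int_IG_I(x,t)\ dt=\rho_I(x)^s\qquad\text{for }x\in I.
\end{equation}

The positivity of $G_I$ yields Hardy inequalities through the Schur test.

\begin{lemma}\label{lem:schur}
Let $g\in C^\infty(\overline I)$ be positive and $\Phi:=\cG_Ig$. Then
\[
\cE_s(v)\geq\int_I\frac{g}{\Phi}\,v^2\ dx\qquad\text{for all }v\in C^\infty_c(I).
\]
\end{lemma}

\begin{proof}
The function $\Phi$ is smooth and positive in $I$. Let $h:=v/\Phi\in C^\infty_c(I)$ and $X:=\int_Ig\,\Phi\,h^2\,dx$. Since $G_I$ is symmetric and positive and $2h(x)h(t)\leq h(x)^2+h(t)^2$,
\[
\cE_s(\cG_I(gh))=\int_I\int_IG_I(x,t)g(x)g(t)h(x)h(t)\ dx\,dt\leq X.
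\]
Hence $X=\int_Ighv\,dx=\cE_s(\cG_I(gh),v)\leq X^{1/2}\cE_s(v)^{1/2}$.
\end{proof}

\subsection{Point inversions}

Let $K_s\varphi(x):=|x|^{2s-1}\varphi(1/x)$. By \cite[Proposition 1.6]{ADFJS19} (see also \cite[Lemma 3]{DG17}), for all $s>0$ and $\varphi\in C^\infty_c(\R\setminus\{0\})$,
\begin{equation}\label{kelvin}
\Ds K_s\varphi(x)=|x|^{-1-2s}\big(\Ds\varphi\big)(1/x)\qquad\text{for }x\neq0.
\end{equation}

\begin{lemma}\label{lem:inv}
If $y\in\R\setminus\overline I$, then
\begin{equation}\label{inv}
\Gamma(2s+1)\int_IG_I(x,t)\frac{|\rho_I(y)|^s}{|t-y|^{1+2s}}\ dt=\frac{\rho_I(x)^s}{|x-y|}\qquad\text{for }x\in I.
\end{equation}
\end{lemma}

\begin{proof}
After a translation, $y=0$. Let $J:=\{1/x:x\in I\}$. By \eqref{kelvin} and a change of variables, the bijection $K_s:C^\infty_c(J)\to C^\infty_c(I)$ preserves $\cE_s$. It therefore extends to an isometry of $\cH^s_0(J)$ onto $\cH^s_0(I)$, given by the same formula. For $\varphi\in C^\infty_c(J)$,
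\[
\cE_s(K_s\tau_J,K_s\varphi)=\int_J\varphi\ dx=\int_I|x|^{-1-2s}K_s\varphi\ dx,
\]
so $K_s\tau_J=\cG_I(|\cdot|^{-1-2s})$. Now \eqref{inv} follows from \eqref{tauI} for $J$ and from $\rho_J(1/x)=\rho_I(x)/(|\rho_I(0)|\,x^2)$.
\end{proof}

\subsection{Rearrangements}

Let $f,g,k$ be nonnegative measurable functions on $\R^N$ whose positive superlevel sets have finite measure. The inequalities of Hardy--Littlewood and of Riesz \cite[Theorems 3.4 and 3.7]{LL01} state that
\begin{equation}\label{riesz}
\int fg\ dx\leq\int f^*g^*\ dx,\qquad \iint f(x)k(x-y)g(y)\ dx\,dy\leq\iint f^*(x)k^*(x-y)g^*(y)\ dx\,dy.
\end{equation}

\section{The Hardy inequality}\label{hardy:sec}

\subsection{The weight}

Formula \eqref{weight} defines $\varrho_\Omega:\Omega\to(0,\infty]$ for every open set $\Omega$, and $\varrho_\Omega$ increases with $\Omega$. If $|\Omega|<\infty$, then $\varrho_\Omega$ is finite and continuous. Moreover, $\varrho_{r\Omega}(rx)=r^2\varrho_\Omega(x)$ for $r>0$, and $\varrho_I=\rho_I$ in an interval $I$.

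For $x\in\R^N$ and $e\in\Sph$ let $\Omega_{x,e}:=\{t\in\R:x+te\in\Omega\}$. Polar coordinates give
\begin{equation}\label{average}
\log\varrho_\Omega(x)=\int_{\Sph}\log\varrho_{\Omega_{x,e}}(0)\ de\qquad\text{for }x\in\Omega.
\end{equation}
If $\Omega=B_R$, then $\varrho_{\Omega_{x,e}}(0)$ is the product of the lengths into which $x$ divides a chord. This product is $R^2-|x|^2$ for every $e$, so $\varrho_{B_R}(x)=R^2-|x|^2$. Finally, by Fubini's theorem,
\begin{equation}\label{layer}
\log\varrho_\Omega(x)=2\log\eps-\frac2N+\frac2{|B|}\int_\eps^\infty\frac{|\Omega\cap B_t(x)|}{t^{N+1}}\ dt\qquad\text{if }B_\eps(x)\subset\Omega.
\end{equation}

\subsection{Finite unions of intervals}

In this subsection $E=I_1\cup\dots\cup I_n$, where $I_j=(a_j,b_j)$ and
\[
-\infty<a_1<b_1<a_2<\dots<a_n<b_n<\infty.
\]
We set
\[
\rho_j:=\rho_{I_j},\qquad q_j(x):=\prod_{i<j}\frac{x-a_i}{x-b_i}\ \prod_{i>j}\frac{b_i-x}{a_i-x}.
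\]
By \eqref{weight},
\begin{equation}\label{rhoE}
\varrho_E=\rho_j\,q_j\quad\text{and}\quad q_j\geq1\qquad\text{in }I_j.
\end{equation}
Let $\beta:=\min\{s,\frac12\}$, so that
\begin{equation}\label{beta}
0<\beta<1,\qquad\beta\leq s,\qquad\sin(\pi\beta)\geq|\sin(\pi s)|.
\end{equation}
We define, on the whole of $E$,
\[
\Phi_j:=|\rho_j|^s\,|q_j|^\beta.
\]
The next lemma shows that $\Phi_j$ solves an equation in $I_j$ whose right-hand side is generated by the values of $\Phi_j$ on the other intervals.

\begin{lemma}\label{lem:Phi}
In $I_j$ we have $\Phi_j=\Gamma(2s+1)\,\cG_{I_j}g_j$, where
\[
g_j(x):=1+\frac{\sin(\pi\beta)}{\pi}\int_{E\setminus I_j}\frac{\Phi_j(y)}{|x-y|^{1+2s}}\ dy.
\]
\end{lemma}

\begin{proof}
Let $E_-$ and $E_+$ be the parts of $E$ to the left and to the right of $I_j$. The function
\[
w(z):=\exp\Big(\beta\int_{E_-}\frac{dy}{z-y}+\beta\int_{E_+}\frac{dy}{y-z}\Big)
\]
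is holomorphic in $\mathbb C\setminus\overline{E_-\cup E_+}$. It satisfies $|w|=|q_j|^\beta$, it equals $q_j^\beta$ on $I_j$, and $w(z)=1+O(1/|z|)$ at infinity. Near each endpoint $c$ of $E_-\cup E_+$ it is $O(|z-c|^{-\beta})$. Its boundary values are
\[
w(y\pm i0)=|q_j(y)|^\beta e^{\mp i\pi\beta}\quad\text{on }E_-,\qquad w(y\pm i0)=|q_j(y)|^\beta e^{\pm i\pi\beta}\quad\text{on }E_+.
\]
Since $\beta<1$, we may shrink the contour in Cauchy's formula for $w-1$ onto the cuts. For $x\in I_j$ this gives
\[
q_j(x)^\beta=1+\frac1{2\pi i}\int_{E_-\cup E_+}\frac{w(y+i0)-w(y-i0)}{y-x}\ dy=1+\frac{\sin(\pi\beta)}{\pi}\int_{E\setminus I_j}\frac{|q_j(y)|^\beta}{|x-y|}\ dy.
\]
Multiply by $\rho_j(x)^s$, and use \eqref{tauI} for the first term and \eqref{inv} under the integral sign. The claim follows from Tonelli's theorem. Note that $g_j\in C^\infty(\overline{I_j})$, because $\Phi_j$ is integrable on $E$ and $E\setminus I_j$ has positive distance from $I_j$.
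\end{proof}

\begin{lemma}\label{lem:ratio}
If $i<j$, $y\in I_i$, and $x\in I_j$, then $\Phi_j(y)\,\Phi_i(x)\geq\Phi_j(x)\,\Phi_i(y)$.
\end{lemma}

\begin{proof}
We have $\Phi_j=|\rho_j|^{s-\beta}|\rho_jq_j|^\beta$ with $s-\beta\geq0$, so it suffices to check the inequality for $|\rho_j|$ and for $|\rho_jq_j|$ in place of $\Phi_j$. For the first,
\[
\frac{|\rho_j(y)|\,|\rho_i(x)|}{\rho_j(x)\,\rho_i(y)}=\frac{a_j-y}{b_i-y}\cdot\frac{b_j-y}{b_j-x}\cdot\frac{x-a_i}{y-a_i}\cdot\frac{x-b_i}{x-a_j},
\]
and each factor is larger than $1$. For the second, the definition of $q_j$ gives
\[
\frac{\rho_j(t)q_j(t)}{\rho_i(t)q_i(t)}=\prod_{k=i}^{j-1}\Big(\frac{t-a_{k+1}}{t-b_k}\Big)^2.
\]
Each factor is larger than $1$ at $t=y$ and smaller than $1$ at $t=x$.
\end{proof}

\subsection{Arbitrary open sets}

We start with dimension one.

\begin{prop}\label{prop:1D}
Let $s>0$, let $E\subset\R$ be open, and let $u\in C^\infty_c(E)$. Then
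\[
\cE_s(u)\geq\Gamma(2s+1)\int_E\frac{u^2}{\varrho_E^s}\ dx.
\]
\end{prop}

\begin{proof}
The support of $u$ lies in a finite union of bounded open intervals which are contained in $E$ and have disjoint closures. Since $\varrho_E$ increases with $E$, we may assume that $E$ is such a union, and we use the notation of the previous subsection. Let $u_j:=u\,\chi_{I_j}\in C^\infty_c(I_j)$. By Lemmas \ref{lem:schur} and \ref{lem:Phi},
\[
\frac{\cE_s(u_j)}{\Gamma(2s+1)}\geq\int_{I_j}\frac{u^2}{\Phi_j}\ dx+\frac{\sin(\pi\beta)}{\pi}\sum_{i\neq j}\int_{I_j}\int_{I_i}\frac{\Phi_j(y)}{\Phi_j(x)}\,\frac{u(x)^2}{|x-y|^{1+2s}}\ dy\,dx.
\]
By Lemma \ref{lem:cross} and \eqref{beta}, for $i\neq j$,
\[
\frac{\cE_s(u_i,u_j)}{\Gamma(2s+1)}\geq-\frac{\sin(\pi\beta)}{\pi}\int_{I_j}\int_{I_i}\frac{|u(x)u(y)|}{|x-y|^{1+2s}}\ dy\,dx.
\]
Adding these inequalities, we obtain
\[
\frac{\cE_s(u)}{\Gamma(2s+1)}\geq\sum_{j=1}^n\int_{I_j}\frac{u^2}{\Phi_j}\ dx+\frac{\sin(\pi\beta)}{\pi}\sum_{i<j}\int_{I_j}\int_{I_i}\frac{R_{ij}(x,y)}{|x-y|^{1+2s}}\ dy\,dx,
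\]
where
\[
R_{ij}(x,y):=\frac{\Phi_j(y)}{\Phi_j(x)}\,u(x)^2+\frac{\Phi_i(x)}{\Phi_i(y)}\,u(y)^2-2|u(x)u(y)|.
\]
By Lemma \ref{lem:ratio}, the product of the two quotients is at least $1$, and thus $R_{ij}\geq0$. To conclude, note that $\Phi_j\leq\rho_j^sq_j^s=\varrho_E^s$ in $I_j$, by \eqref{rhoE} and \eqref{beta}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:Hardy}]
By Fatou's lemma, we may assume that $u\in C^\infty_c(\Omega)$. Fix $e\in\Sph$. For $y\in e^\perp$ let $u_{y,e}(t):=u(y+te)$, which belongs to $C^\infty_c(\Omega_{y,e})$. Plancherel's theorem in $y$ and Proposition \ref{prop:1D} give
\begin{equation}\label{slice}
\int_{\R^N}|\xi\cdot e|^{2s}|\cF u|^2\ d\xi=\int_{e^\perp}\cE_s(u_{y,e})\ dy\geq\Gamma(2s+1)\int_\Omega\frac{u(x)^2}{\varrho_{\Omega_{x,e}}(0)^s}\ dx.
\end{equation}
By the duplication formula for the Gamma function,
\[
\int_{\Sph}|\xi\cdot e|^{2s}\ de=\frac{\Gamma(\frac N2)\,\Gamma(s+\frac12)}{\sqrt\pi\ \Gamma(\frac N2+s)}\,|\xi|^{2s}=\frac{\Gamma(2s+1)}{\Lambda_{N,s}}\,|\xi|^{2s}.
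\]
By Jensen's inequality and \eqref{average},
\[
\int_{\Sph}\varrho_{\Omega_{x,e}}(0)^{-s}\ de\geq\varrho_\Omega(x)^{-s}.
\]
Thus \eqref{Hardy} follows by integrating \eqref{slice} in $e$. If $\Omega$ is a ball, then $\Lambda_{N,s}\tau_\Omega=\varrho_\Omega^s$ by \eqref{ball}, and for $u=\tau_\Omega$ both sides of \eqref{Hardy} equal $T_s(\Omega)$.
\end{proof}

\section{Comparison with the ball}\label{comp:sec}

\subsection{Rearrangement of the weight}

\begin{lemma}\label{lem:riesz}
Let $\Omega\subset\R^N$ be open with $|\Omega|=|B|$. Let $g\geq0$ be a bounded measurable function which vanishes outside a compact subset of $\Omega$ and satisfies $\int g\,dx=1$. Then
\[
\int g\log\varrho_\Omega\ dx\leq\int g^*\log\varrho_B\ dx-c_N\,\cA(\Omega)^2.
\]
\end{lemma}

\begin{proof}
A compact subset of $\Omega$ has measure less than $|B|$, so $g^*$ has compact support in $B$. For $t>0$ let
\[
D(t):=\int g^*(x)\,|B\cap B_t(x)|\ dx-\int g(x)\,|\Omega\cap B_t(x)|\ dx.
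\]
Then $D\geq0$ by Riesz's inequality, and $D(t)=0$ for small $t$. By \eqref{layer},
\begin{equation}\label{deficit}
\int g^*\log\varrho_B\ dx-\int g\log\varrho_\Omega\ dx=\frac2{|B|}\int_0^\infty\frac{D(t)}{t^{N+1}}\ dt\geq\frac{1}{12^{N+2}|B|}\int_0^{12}2t\,D(t)\ dt=\frac{Q-Q^*}{12^{N+2}|B|},
\end{equation}
where
\begin{align*}
Q&:=\int g(x)\int_\Omega\min\{|x-y|,12\}^2\ dy\,dx,\\
Q^*&:=\int g^*(x)\int_B|x-y|^2\ dy\,dx=\int_B|y|^2\ dy+|B|\int g^*(x)|x|^2\ dx\leq2|B|.
\end{align*}
It remains to show that
\begin{equation}\label{claim}
Q-Q^*\geq\frac{|B|}{8N}\,\cA(\Omega)^2.
\end{equation}
Since $\cA(\Omega)\leq2$, this is clear if $Q>4|B|$. So let $Q\leq4|B|$. Then there is $x_0\in\R^N$ with
\begin{equation}\label{x0}
\int_\Omega\min\{|x_0-y|,12\}^2\ dy\leq4|B|.
\end{equation}
Let $\Pi$ be the nearest point projection onto $\overline{B_6(x_0)}$, and set
\[
z_1:=\frac1{|B|}\int_\Omega\Pi y\ dy,\qquad z_2:=\int g(x)\,\Pi x\ dx.
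\]
Since $|\Pi x-\Pi y|\leq\min\{|x-y|,12\}$, expanding the square gives
\begin{equation}\label{variance}
Q\geq\int_\Omega|\Pi y-z_1|^2\ dy+|B|\int g(x)\,|\Pi x-z_2|^2\ dx+|B|\,|z_1-z_2|^2.
\end{equation}
We have $|z_1-x_0|\leq2$ by \eqref{x0} and the Cauchy--Schwarz inequality, and $|z_1-z_2|\leq2$ by \eqref{variance}. Hence $B_2(z_1)$ and $B_2(z_2)$ are contained in $B_6(x_0)$, which implies
\[
|\Pi x-z_k|^2\geq m_k(x):=\min\{|x-z_k|^2,4\}\qquad\text{for }x\in\R^N,\ k=1,2.
\]
The Hardy--Littlewood inequality, applied to $g$ and $4-m_2$, gives
\begin{equation}\label{m2}
\int g\,m_2\ dx\geq\int g^*(x)|x|^2\ dx.
\end{equation}
Next, write $|B_1(z_1)\setminus\Omega|=\alpha|B|$, so that $\alpha\geq\cA(\Omega)/2$. We use that $|\Omega|=|B|$, that $m_1\geq1$ outside $B_1(z_1)$, and that $1-r^2\geq(1-r^N)/N$ for $r\in[0,1]$. This yields
\begin{equation}\label{m1}
\int_\Omega m_1\ dy-\int_B|y|^2\ dy\geq\int_{B_1(z_1)\setminus\Omega}(1-m_1)\ dy\geq\frac1N\int_{B_1(z_1)\setminus\Omega}\big(1-|y-z_1|^N\big)\ dy\geq\frac{|B|\,\alpha^2}{2N},
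\end{equation}
where the last step holds because $1-|y-z_1|^N$ is uniformly distributed in $(0,1)$ on $B_1(z_1)$. Now \eqref{claim} follows from \eqref{variance}, \eqref{m2}, and \eqref{m1}.
\end{proof}

\begin{prop}\label{prop:conc}
Let $s>0$, let $\Omega\subset\R^N$ be open with $0<|\Omega|<\infty$, and let $A\subset\Omega$ be measurable. Then
\[
\int_A\varrho_\Omega^s\ dx\leq e^{-c_Ns\,\cA(\Omega)^2}\int_{A^*}\varrho_{\Omega^*}^s\ dx.
\]
\end{prop}

\begin{proof}
By scaling and inner regularity, we may assume that $\Omega^*=B$ and that $A$ is compact with $|A|>0$. Let $Z:=\int_A\varrho_\Omega^s\,dx$ and $g:=Z^{-1}\varrho_\Omega^s\,\chi_A$. Then $\int g\,dx=1$, and $g^*$ is positive exactly on $A^*$. Moreover, $\int_Ag\log g\,dx=\int_{A^*}g^*\log g^*\,dx$. By Lemma \ref{lem:riesz} and Jensen's inequality,
\[
\log Z=\int_Ag\log\frac{\varrho_\Omega^s}{g}\ dx\leq\int_{A^*}g^*\log\frac{\varrho_B^s}{g^*}\ dx-c_Ns\,\cA(\Omega)^2\leq\log\int_{A^*}\varrho_B^s\ dx-c_Ns\,\cA(\Omega)^2.\qedhere
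\]
\end{proof}

\subsection{The torsional rigidity and general loads}

\begin{proof}[Proof of Theorems \ref{thm:SV} and \ref{thm:load}]
Apply Proposition \ref{prop:conc} to the sets $A=\{f^2>t\}$ and integrate in $t>0$. Since $\varrho_{\Omega^*}^s=\Lambda_{N,s}\tau_{\Omega^*}$, we obtain
\[
\int_\Omega f^2\varrho_\Omega^s\ dx\leq\Lambda_{N,s}\,e^{-c_Ns\,\cA(\Omega)^2}\int_{\Omega^*}(f^*)^2\tau_{\Omega^*}\ dx.
\]
By the Cauchy--Schwarz inequality and Theorem \ref{thm:Hardy}, every $u\in\cH^s_0(\Omega)$ therefore satisfies
\begin{equation}\label{general}
\Big(\int_\Omega fu\ dx\Big)^2\leq\int_\Omega f^2\varrho_\Omega^s\ dx\int_\Omega\frac{u^2}{\varrho_\Omega^s}\ dx\leq e^{-c_Ns\,\cA(\Omega)^2}\,\cE_s(u)\int_{\Omega^*}(f^*)^2\tau_{\Omega^*}\ dx.
\end{equation}
For $u=\cG_\Omega f$ we have $\cE_s(u)=\int_\Omega fu\,dx$, and \eqref{load} follows. The choice $f=1$ gives \eqref{SV}. If $T_s(\Omega)=T_s(\Omega^*)$, then $\cA(\Omega)=0$, that is, $\Omega$ is a ball up to a null set.
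\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:L1}]
The first inequality is \eqref{general} with $f=\operatorname{sign}u$. The second follows from the first, because $u=\cG_\Omega f$ satisfies $\cE_s(u)=\int_\Omega fu\,dx\leq\|u\|_1$ when $|f|\leq1$.
\end{proof}

\section{The first eigenvalue}\label{eig:sec}

Until the final remarks we assume that $s\in(0,1)$ and $|\Omega|=|B|$. We use the following standard facts, see \cite{AL89,BBKRSV09,BCV20}.
\begin{itemize}
\item The semigroup $P_t=e^{-t\Ds}$ on $\R^N$ is the convolution with a positive, bounded, radially decreasing probability density. The semigroup $P_t^\Omega$ of the form $\cE_s$ on $\cH^s_0(\Omega)$ satisfies $0\leq P^\Omega_tf\leq P_tf$ for $f\geq0$.
\item If $v\in\cH^s_0(\Omega)$, then $v^*\in\cH^s_0(B)$ and $\cE_s(v^*)\leq\cE_s(v)$.
\item The infimum $\lambda_s(\Omega)$ is attained by a bounded nonnegative eigenfunction. For $\Omega=B$ it can be chosen radially nonincreasing.
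\end{itemize}

The first lemma is a form of the mass comparison of Ferone and Volzone \cite{FV21}.

\begin{lemma}\label{lem:sub}
Let $f\in L^2(\Omega)$ be nonnegative and $v:=\cG_\Omega f$. If $\psi\in\cH^s_0(B)$ is nonnegative and radially nonincreasing, then $\cE_s(v^*,\psi)\leq\int f^*\psi\,dx$.
\end{lemma}

\begin{proof}
Since $v=\int_0^\infty P^\Omega_tf\,dt$, we have $v\geq0$ and
\[
v=P_t^\Omega v+\int_0^tP^\Omega_{t'}f\ dt'\leq P_tv+\int_0^tP_{t'}f\ dt'\qquad\text{for }t>0.
\]
Given $r\in(0,1]$, choose a set $A$ with $|A|=|B_r|$ and $\int_Av\,dx=\int_{B_r}v^*\,dx$. Integrating over $A$ and using Riesz's inequality, we get
\[
\int_{B_r}(v^*-P_tv^*)\ dx\leq\int_0^t\int_{B_r}P_{t'}f^*\ dx\,dt'.
\]
The function $\psi$ is a superposition of the functions $\chi_{B_r}$ with a nonnegative measure. Hence
\[
\int\frac{v^*-P_tv^*}{t}\,\psi\ dx\leq\frac1t\int_0^t\int\psi\,P_{t'}f^*\ dx\,dt'.
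\]
The claim follows by letting $t\to0$.
\end{proof}

Next we show that, in the ball, the solution for a decreasing load is a superposition of torsion functions. Let
\[
\theta:=\Big(\int_B(1-|y|^2)^{s-1}\ dy\Big)^{-1}.
\]

\begin{lemma}\label{lem:cone}
Let $f\in L^\infty(B)$ be nonnegative and radially nonincreasing. Then $\cG_Bf-\theta\|f\|_1\tau_B$ is nonnegative and radially nonincreasing.
\end{lemma}

\begin{proof}
The function
\[
\bar f(r):=\theta\int_Bf(ry)(1-|y|^2)^{s-1}\ dy,\qquad r\in(0,1],
\]
is nonnegative, bounded, continuous, and nonincreasing. Let $\mu$ be the finite nonnegative measure on $(0,1]$ with $\mu([r,1])=\bar f(r)$. Since $s<1$, we have $\mu(\{1\})=\bar f(1)\geq\theta\|f\|_1$. It therefore suffices to show that $\cG_Bf$ equals
\[
w:=\int_{(0,1]}\tau_{B_r}\ d\mu(r)\in\cH^s_0(B).
\]
Write $T(r):=T_s(B_r)$. Then $\cE_s(\tau_{B_r},\tau_{B_t})=T(\min\{r,t\})$, and differentiating \eqref{ball} in the radius gives $\frac d{dr}\int f\tau_{B_r}\,dx=\bar f(r)\,T'(r)$. Hence, for $t\in(0,1]$,
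\[
\cE_s(w,\tau_{B_t})=\int_0^tT'(r)\,\mu([r,1])\ dr=\int f\,\tau_{B_t}\ dx=\cE_s(\cG_Bf,\tau_{B_t}).
\]
So the radial function $w-\cG_Bf$ is orthogonal to all $\tau_{B_t}$. These functions span a dense subspace of the radial functions in $\cH^s_0(B)$. Indeed, a radial $\varphi\in C^\infty_c(B)$ has the form $\varphi(x)=h(|x|^2)$ with $h$ smooth, and Abel's inversion formula gives
\[
\varphi(x)=\int_0^1(r-|x|^2)_+^s\,k(r)\ dr,\qquad k(r):=\frac1{\Gamma(1+s)\Gamma(1-s)}\int_r^1\frac{h''(t)}{(t-r)^s}\ dt.
\]
Thus $w=\cG_Bf$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:FK}]
By scaling, $|\Omega|=|B|$. Let $\lambda:=\lambda_s(\Omega)$, $\lambda_0:=\lambda_s(B)$, and $\delta:=T_s(B)-T_s(\Omega)\geq0$. Let $u$ and $\phi$ be nonnegative first eigenfunctions of $\Omega$ and $B$, with $\phi$ radially nonincreasing.

We first apply Lemma \ref{lem:sub} with $f=1$ and $\psi=\cG_Bu^*-\theta\|u\|_1\tau_B$, which is admissible by Lemma \ref{lem:cone}. This gives
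\[
\int u^*(\tau_\Omega)^*\ dx-\theta\|u\|_1T_s(\Omega)\leq\int u^*\tau_B\ dx-\theta\|u\|_1T_s(B).
\]
By the Hardy--Littlewood inequality, $\int u^*(\tau_\Omega)^*\,dx\geq\int u\,\tau_\Omega\,dx=\|u\|_1/\lambda$. Therefore
\begin{equation}\label{step1}
\lambda\int u^*\tau_B\ dx-\|u\|_1\geq\theta\lambda\,\|u\|_1\,\delta.
\end{equation}
We now apply Lemma \ref{lem:sub} with $f=\lambda u$ and $\psi=\phi-\theta\lambda_0\|\phi\|_1\tau_B$. This is admissible by Lemma \ref{lem:cone}, because $\phi=\cG_B(\lambda_0\phi)$. We obtain
\[
\lambda_0\int u^*\phi\ dx-\theta\lambda_0\|\phi\|_1\|u\|_1\leq\lambda\int u^*\phi\ dx-\theta\lambda_0\|\phi\|_1\,\lambda\int u^*\tau_B\ dx.
\]
Together with \eqref{step1}, this yields
\[
(\lambda-\lambda_0)\int u^*\phi\ dx\geq\theta^2\lambda\lambda_0\,\|\phi\|_1\|u\|_1\,\delta.
\]
Since $0<\int u^*\phi\,dx\leq\|\phi\|_\infty\|u\|_1$, we conclude that $\lambda\geq\lambda_0$ and
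\[
\frac{\lambda}{\lambda_0}-1\geq\theta^2\lambda_0\frac{\|\phi\|_1}{\|\phi\|_\infty}\,\delta.
\]
Finally, $c_Ns\,\cA(\Omega)^2\leq1$, so Theorem \ref{thm:SV} gives $\delta\geq\frac12c_Ns\,T_s(B)\,\cA(\Omega)^2$.
\end{proof}

\begin{remark}\label{rem:final}
In these final comments $s>0$ is again arbitrary.
\begin{enumerate}
\item[$(i)$] \emph{Optimality.} Let $N\geq2$, $M_\eps:=\operatorname{diag}(e^\eps,e^{-\eps},1,\dots,1)$, and $\Omega_\eps:=M_\eps^{-1}B$. If $v\in\cH^s_0(B)$ is radial, then
\[
\cE_s(v(M_\eps\,\cdot))=m(\eps)\,\cE_s(v),\qquad m(\eps):=\int_{\Sph}|M_\eps e|^{2s}\ de.
\]
Hence $T_s(\Omega_\eps)\geq T_s(B)/m(\eps)$ and, for $s<1$, $\lambda_s(\Omega_\eps)\leq m(\eps)\lambda_s(B)$. The function $m$ is smooth and even with $m(0)=1$, whereas $\cA(\Omega_\eps)\geq c|\eps|$ for small $\eps$. So the exponent $2$ cannot be lowered in \eqref{SV} or in \eqref{FK}. Since $m(\eps)\leq e^{2s|\eps|}$, the factor $s$ in \eqref{SV} has the optimal order both as $s\to0$ and as $s\to\infty$.

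\item[$(ii)$] \emph{The eigenvalue for $s>1$.} Taking $f=u$ in \eqref{general} gives $\lambda_s(\Omega)\geq e^{c_Ns\cA(\Omega)^2}/\tau_{\Omega^*}(0)$. On the other hand, testing with the torsion function and using $(1-|x|^2)^2\geq1-2|x|^2$ gives $\lambda_s(\Omega^*)\leq2^{N/2}/\tau_{\Omega^*}(0)$. Therefore
\[
\lambda_s(\Omega)\geq2^{-N/2}\,e^{c_Ns\,\cA(\Omega)^2}\,\lambda_s(\Omega^*)\qquad\text{for all }s>0.
\]
This is the Faber--Krahn inequality up to a factor independent of $s$. We are not able to remove that factor.

\item[$(iii)$] \emph{The eigenvalue for $s=1$.} The Kohler-Jobin inequality \cite{KJ78} states that balls minimize $T_1^{2/(N+2)}\lambda_1$. Combined with \eqref{SV}, it gives the theorem of \cite{BDV15} with an explicit constant:
\[
\lambda_1(\Omega)\geq\exp\Big(\frac{2c_N}{N+2}\,\cA(\Omega)^2\Big)\,\lambda_1(\Omega^*).
\]
\end{enumerate}
\end{remark}

\begin{thebibliography}{99}

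\bibitem{ADFJS19} N. Abatangelo, S. Dipierro, M.M. Fall, S. Jarohs, and A. Salda\~na, \emph{Positive powers of the Laplacian in the half-space under Dirichlet boundary conditions}, Discrete Contin. Dyn. Syst. 39 (2019), 1205--1235.

\bibitem{AJ24} N. Abatangelo and S. Jarohs, \emph{Oscillatory phenomena for higher-order fractional Laplacians}, Publ. Mat. 68 (2024).

\bibitem{AJS18a} N. Abatangelo, S. Jarohs, and A. Salda\~na, \emph{Green function and Martin kernel for higher-order fractional Laplacians in balls}, Nonlinear Anal. 175 (2018), 173--190.

\bibitem{AJS18b} N. Abatangelo, S. Jarohs, and A. Salda\~na, \emph{On the loss of maximum principles for higher-order fractional Laplacians}, Proc. Amer. Math. Soc. 146 (2018), 4823--4835.

\bibitem{AL89} F.J. Almgren and E.H. Lieb, \emph{Symmetric decreasing rearrangement is sometimes continuous}, J. Amer. Math. Soc. 2 (1989), 683--773.

\bibitem{AB95} M.S. Ashbaugh and R.D. Benguria, \emph{On Rayleigh's conjecture for the clamped plate and its generalization to three dimensions}, Duke Math. J. 78 (1995), 1--17.

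\bibitem{ABLL25} M.S. Ashbaugh, D. Bucur, R.S. Laugesen, and R. Leylekian, \emph{Fourth order Saint-Venant inequalities: maximizing torsion and mean deflection among clamped plates}, preprint, 2025.

\bibitem{BBKRSV09} K. Bogdan, T. Byczkowski, T. Kulczycki, M. Ryznar, R. Song, and Z. Vondra\v{c}ek, \emph{Potential Analysis of Stable Processes and its Extensions}, Lecture Notes in Math. 1980, Springer, 2009.

\bibitem{BCV20} L. Brasco, E. Cinti, and S. Vita, \emph{A quantitative stability estimate for the fractional Faber--Krahn inequality}, J. Funct. Anal. 279 (2020), 108560.

\bibitem{BDV15} L. Brasco, G. De Philippis, and B. Velichkov, \emph{Faber--Krahn inequalities in sharp quantitative form}, Duke Math. J. 164 (2015), 1777--1831.

\bibitem{CW19} H. Chen and T. Weth, \emph{The Dirichlet problem for the logarithmic Laplacian}, Comm. Partial Differential Equations 44 (2019), 1100--1139.

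\bibitem{C17} M. Christ, \emph{A sharpened Riesz--Sobolev inequality}, arXiv:1706.02007.

\bibitem{D84} E.B. Davies, \emph{Some norm bounds and quadratic form inequalities for Schr\"odinger operators II}, J. Operator Theory 12 (1984), 177--196.

\bibitem{DG17} S. Dipierro and H.-C. Grunau, \emph{Boggio's formula for fractional polyharmonic Dirichlet problems}, Ann. Mat. Pura Appl. 196 (2017), 1327--1344.

\bibitem{DKK17} B. Dyda, A. Kuznetsov, and M. Kwa\'snicki, \emph{Fractional Laplace operator and Meijer G-function}, Constr. Approx. 45 (2017), 427--448.

\bibitem{FV21} V. Ferone and B. Volzone, \emph{Symmetrization for fractional elliptic problems: a direct approach}, Arch. Ration. Mech. Anal. 239 (2021), 1733--1770.

\bibitem{FL21} R.L. Frank and E.H. Lieb, \emph{Proof of spherical flocking based on quantitative rearrangement inequalities}, Ann. Sc. Norm. Super. Pisa Cl. Sci. 22 (2021), 1241--1263.

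\bibitem{GGS10} F. Gazzola, H.-C. Grunau, and G. Sweers, \emph{Polyharmonic Boundary Value Problems}, Lecture Notes in Math. 1991, Springer, 2010.

\bibitem{GS14} H.-C. Grunau and G. Sweers, \emph{A clamped plate with a uniform weight may change sign}, Discrete Contin. Dyn. Syst. Ser. S 7 (2014), 761--766.

\bibitem{HL22} J. Haddad and M. Ludwig, \emph{Affine Hardy--Littlewood--Sobolev inequalities}, preprint, 2022.

\bibitem{JSW20} S. Jarohs, A. Salda\~na, and T. Weth, \emph{A new look at the fractional Poisson problem via the logarithmic Laplacian}, J. Funct. Anal. 279 (2020), 108732.

\bibitem{KJ78} M.-T. Kohler-Jobin, \emph{Une m\'ethode de comparaison isop\'erim\'etrique de fonctionnelles de domaines de la physique math\'ematique I}, Z. Angew. Math. Phys. 29 (1978), 757--766.

\bibitem{LL01} E.H. Lieb and M. Loss, \emph{Analysis}, 2nd ed., Amer. Math. Soc., 2001.

\bibitem{LS10} M. Loss and C. Sloane, \emph{Hardy inequalities for fractional integrals on general domains}, J. Funct. Anal. 259 (2010), 1369--1379.

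\bibitem{N95} N.S. Nadirashvili, \emph{Rayleigh's conjecture on the principal frequency of the clamped plate}, Arch. Rational Mech. Anal. 129 (1995), 1--10.

\bibitem{O99} M.P. Owen, \emph{The Hardy--Rellich inequality for polyharmonic operators}, Proc. Roy. Soc. Edinburgh Sect. A 129 (1999), 825--839.

\bibitem{P48} G. P\'olya, \emph{Torsional rigidity, principal frequency, electrostatic capacity and symmetrization}, Quart. Appl. Math. 6 (1948), 267--277.

\end{thebibliography}

\end{document}
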